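\documentclass{amsart}
\usepackage{amssymb,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Lens space surgeries of small dilatation and the Berge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Berge conjecture for knots of small dilatation, up to finitely many exceptions: for every $P$, all but finitely many lens space surgeries on hyperbolic knots of normalized dilatation at most $P$ arise from Berge's construction. With no assumption on the dilatation, we show that a lens space surgery is a Berge surgery as soon as a shortest periodic orbit of the monodromy lies on a Heegaard torus of the lens space. The main tool is a criterion, proved with sutured Floer homology, for an arc in a solid torus to be trivial.
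\end{abstract}

\maketitle

\section{Introduction}

Two problems govern the study of Dehn surgeries between lens spaces: to decide which pairs of lens spaces are related by a surgery, and to find the knots responsible. Greene \cite{Gre13} solved the first when one of the spaces is $S^3$, and Wu and Yang \cite{WY} solved it, up to four cases, for distance one surgeries between the spaces $L(n,1)$. The second is open even for $S^3$. There the Berge conjecture \cite{Ber} predicts that every integral lens space surgery is a \emph{Berge surgery}, that is, the surface framed surgery on a doubly primitive knot. This paper is about that conjecture.

The conjecture is known for non-hyperbolic knots (see \cite{SS} for references). Baker \cite{Bak} proved it for slopes $p\geq 4g-1$, where $g$ is the genus, and Li, Moriah and Pinsky \cite{LMP} proved it for knots of tunnel number one. Recently Schmalian and Sivek \cite{SS} settled the case $g\leq5$ by computing the dilatation of the monodromy; see also Guo \cite{Guo}. Baldwin and Sivek \cite{BS} used fixed points of the monodromy to treat knots of order at most five in $S^1\times S^2$.

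We also study the monodromy, but in large genus. A hyperbolic knot $K$ with a lens space surgery is fibered, and its monodromy is pseudo-Anosov with some dilatation $\lambda(K)$. The \emph{normalized dilatation} of $K$ is $\lambda(K)^{2g-1}$. Bounding this number is the meaning of ``small dilatation'' in the work of Farb, Leininger and Margalit \cite{FLM}. Our main result is the following.

\begin{theorem}\label{main}
For every $P>1$, all but finitely many lens space surgeries on hyperbolic knots in $S^3$ of normalized dilatation at most $P$ are Berge surgeries.
\end{theorem}

\begin{remark}
For large $P$ the theorem concerns infinitely many knots. For example, twisting a hyperbolic Berge--Gabai braid along its axis gives such a family, because the projective classes of the fibers converge to the fibered class of the braid disk \cite{Fri}. The theorem falls short of the full conjecture: we know no bound on the dilatation of a possible counterexample, and we do not list the exceptions.
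\end{remark}

Theorem \ref{main} rests on a criterion in which the dilatation plays no part.

\begin{theorem}\label{criterion}
Let $K\subset S^3$ be a non-trivial knot with a minimal genus Seifert surface $F$ of genus $g$, and let $p>0$ be an integer such that $p$-surgery on $K$ is a lens space $L$. Suppose that a knot $\gamma\subset S^3-K$ satisfies:
\begin{enumerate}
\item $\gamma$ meets $F$ transversely in $n$ points of the same sign, where $0<2n\leq p-2g+1$;
\item as a knot in $L$, it lies on a Heegaard torus.
\end{enumerate}
Then the surgery is a Berge surgery.
\end{theorem}

Nothing is assumed about how the Heegaard torus meets the surgery dual of $K$. For hyperbolic $K$, a shortest closed orbit of the suspension flow always satisfies (1), by Lemma \ref{short}. This gives:

\begin{corollary}
A lens space surgery on a hyperbolic knot is a Berge surgery if some closed orbit of least period lies on a Heegaard torus of the lens space.
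\end{corollary}

To prove Theorem \ref{criterion} we find a Heegaard torus that meets the dual knot twice, and then show that both resulting arcs are \emph{trivial}, meaning boundary parallel. The second step is the following theorem.

\begin{theorem}\label{arc}
Let $\kappa$ be a properly embedded arc in a solid torus $V$. Identify $\partial V$ with $\R^2/\Z^2$ so that the ends of $\kappa$ are $z=(0,0)$ and $w=(\frac12,\frac12)$, and let $d_1,\dots,d_4$ be the four diagonal segments from $z$ to $w$, in cyclic order. Let $G$ be a properly embedded oriented surface in the exterior of $\kappa$, with no closed components. Suppose that $\partial G$ consists of $m_i$ copies of each $d_i$, all oriented from $z$ to $w$, joined up by $\sum m_i>0$ arcs running along $\kappa$. If
\[-\chi(G)<m_i+m_{i+1}\qquad\text{for all } i\in\Z/4,\]
then $\kappa$ is trivial.
\end{theorem}

\subsection*{Organization}
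Section \ref{hom} fixes notation and finds a short periodic orbit. Section \ref{floer} reviews the Floer homology of theta graphs, which Section \ref{arcs} uses to prove Theorem \ref{arc}. Section \ref{graphs} sets up graphs of intersection. Section \ref{org} divides the proof of Theorem \ref{criterion} into cases, and Sections \ref{cores} and \ref{torus} treat them. Section \ref{small} proves Theorem \ref{main}.

\section{Homological preliminaries}\label{hom}

Throughout, $K$, $F$, $g$, $p$ and $L$ are as in Theorem \ref{criterion}. By the cyclic surgery theorem \cite{CGLS}, every lens space surgery on a hyperbolic knot has this form, up to mirroring. Let $M$ be the exterior of $K$, let $\mu$ be the surgery slope, and let $K'\subset L$ be the dual knot. The surgery is a Berge surgery exactly when $K'$ is \emph{$1$-bridge}, that is, when some Heegaard torus cuts it into two trivial arcs \cite{Ber}, \cite[Lemma 3]{BDH}. Linking number with $K$ identifies $H_1(L)$ with $\Z/p$. The curve $\partial F$ meets $\mu$ in $p$ points of the same sign, and we put
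\[e=p+\chi(F)=p-2g+1.\]

\subsection{The zeta function}
The knot $K$ is fibered \cite{OS05,Ni}. Write $\phi\colon F\to F$ for the monodromy and $\mathrm{Lef}$ for the Lefschetz number. Since $\Delta_K(t)=\det(1-t\phi_*)$,
\begin{equation}\label{zeta}
\zeta(t):=\frac{\Delta_K(t)}{1-t}=\exp\sum_{d\geq1}\mathrm{Lef}(\phi^d)\frac{t^d}{d}.
\end{equation}
By Ozsv\'ath and Szab\'o \cite{OS05}, every coefficient of $\zeta$ is $0$ or $1$. The torsion coefficient $t_j$ of $K$ is the sum of the coefficients of $\zeta$ in degrees at most $g-1-j$.

\begin{theorem}[Greene {\cite[Sections 2 and 3]{Gre15}}]\label{change}
There is a vector $\sigma\in\Z^m$, with $0\leq\sigma_1\leq\dots\leq\sigma_m$, such that $\sum\sigma_i^2=p$, $\sum\sigma_i=p-2g$ and $\sigma_i\leq1+\sigma_1+\dots+\sigma_{i-1}$. For $0\leq j\leq p/2$, the number $8t_j$ is the least value of $|c|^2-m$ over the $c\in\Z^m$ with odd entries and $c\cdot\sigma\equiv2j-p\pmod{2p}$.
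\end{theorem}

When $K$ is hyperbolic we take $\phi$ to be pseudo-Anosov. We then have the following facts \cite[Theorem 1.2 and Section 3]{SS}, the first of which comes from Gabai and Oertel \cite{GO}. The closed orbits of the suspension flow on $\partial M$ have an integral slope $\delta$, and
\begin{equation}\label{deg}
|\delta-p|\leq1,\qquad p\leq4g-1,\qquad g\geq5.
\end{equation}

\begin{lemma}\label{short}
If $K$ is hyperbolic, a closed orbit of least period $n$ lies in the interior of $M$, and $n\leq\min\{\sqrt p,\,e/2\}$.
\end{lemma}

\begin{proof}
Theorem \ref{change} and \eqref{deg} give $\sigma_m\leq\sqrt p<g$ and $2\sigma_m\leq1+\sum\sigma_i=e$. Put $j=g-1-\sigma_m$. A vector $c$ with odd entries and $|c|^2\leq m+8$ has $|c\cdot\sigma|\leq\sum\sigma_i+2\sigma_m<p-2j$. Hence $t_j\geq2$, and $\zeta$ has a non-zero coefficient in some degree between $1$ and $\sigma_m$. By \eqref{zeta}, some $\phi^d$ with $d\leq\sigma_m$ has a fixed point. Periodic points on $\partial F$ have period $\delta\geq p-1>\sigma_m$.
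\end{proof}

\subsection{Grids}\label{grids}
A \emph{grid} on a torus with marked points $z,w$ is an identification with $\R^2/\Z^2$ as in Theorem \ref{arc}. Any system of disjoint arcs from $z$ to $w$ consists, up to isotopy, of copies of the diagonals of a grid. Indeed, a maximal system of non-parallel arcs cuts the torus into quadrilaterals. By Euler characteristic there are two of them, and the loops at $z$ that cross them serve as coordinate axes.

Three diagonals of a grid cut the torus into a hexagon. By the threefold symmetry of the hexagon, they can be completed to a grid in which any prescribed two of them are opposite.

\section{Preliminaries in Heegaard Floer homology}\label{floer}

We work over $\mathbb F=\Z/2$.

\subsection{Sutured Floer homology}
Let $E$ be an irreducible balanced sutured manifold. The group $SFH(E)$ is relatively graded by $H_1(E)$. Its rank is unchanged by reversing the orientation of $E$ and by decomposing along a product disk \cite{Juh06}. We need two deeper results.

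\begin{theorem}[Juh\'asz \cite{Juh08}, Ni \cite{Ni}]\label{product}
If $SFH(E)$ has rank one, then $E$ is a product sutured manifold.
\end{theorem}

\begin{theorem}[Friedl, Juh\'asz and Rasmussen {\cite[Section 7]{FJR}}]\label{width}
Let $G\subset E$ be a properly embedded oriented surface that meets the sutures in $2k$ points, with every component meeting them. If $x,y\in SFH(E)$ are non-zero and homogeneous, then the difference of their gradings has intersection number at most $k-\chi(G)$ with $G$.
\end{theorem}

\subsection{Theta graphs}
Let $\Theta$ be a theta graph in a lens space $Y$, with edges numbered $0,1,2$. We give its exterior $E$ the three meridians $s_0,s_1,s_2$ as sutures, oriented so that their sum is null-homologous. A sutured diagram for $E$ is a Heegaard diagram for $Y$ with basepoints $z_0,z_1,z_2$. Counting disks with weights $\prod u_i^{n_{z_i}}$ gives a free complex $C(\Theta)$ over $\mathbb F[u_0,u_1,u_2]$, as for knots \cite{OS04,AE}. It has the following properties.
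\begin{itemize}
\item It has one Maslov grading for each basepoint. It is also relatively graded by $H_1(E)$, with $u_i$ in degree $[s_i]$.
\item Setting all variables to $0$ computes $SFH(E)$.
\item Setting $u_i=1$ and the others to $0$ computes $\widehat{HFK}$ of the knot formed by the other two edges.
\item Setting $u_i=U$ and the others to $1$ computes $HF^-(Y)$, which is free over $\mathbb F[U]$.
\end{itemize}
We cancel all constant terms of the differential, so that a homogeneous basis of $SFH(E)$ is a basis of $C(\Theta)$.

\begin{definition}
The graph $\Theta$ is \emph{Floer simple} if $SFH(E)$ has rank $|H_1(Y)|$.
\end{definition}

In that case $C(\Theta)$ has one generator in each ${\rm Spin^c}$ structure and zero differential, so the three knots in $\Theta$ are Floer simple too.

\subsection{Changing the lens space}
Let $V$ be a solid torus. The \emph{order} of a slope $r$ on $\partial V$ is the absolute value of its winding number in $V$. If it is non-zero, it is the order of $H_1$ of the filling $V(r)$.

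\begin{lemma}\label{descent}
Let $r,c$ be a basis of $H_1(\partial V)$ with winding numbers $\ell>\ell'>0$. Let $\Theta$ be a theta graph in the interior of $V$ whose three knots have winding numbers at most $\ell$ in absolute value, one of them equal to $\ell'$. If $\Theta$ is Floer simple in $V(r)$ and in $V(c)$, then it is Floer simple in $V(r-c)$.
\end{lemma}

\begin{proof}
The three sutured groups fit into a surgery exact triangle; the proof in \cite[Section 8]{OS04} allows any number of basepoints. After reversing the orientation of $V$ if necessary, one of its maps is induced by the two-handle cobordism $W$ from $V(r)$ to $V(c)$. It suffices to show that this map is onto.

First forget $\Theta$. The group $H^2(W)\cong\Z$ is generated by the dual of $(\text{core of }V)\times I$, and restriction to the two ends is reduction modulo $\ell$ and $\ell'$. Lift the genus one triple diagram of $W$ to the plane, so that the curves $r,c$ become the coordinate axes and the basepoint becomes $(\frac12,\frac12)+\Z^2$. The meridian of $V$ lifts to the lines $\ell x+\ell'y=s+\epsilon$ with $s\in\Z$. Each line cuts off one holomorphic triangle, and $s$ parametrizes ${\rm Spin^c}(W)$. So $s$ induces multiplication by a power $U^{N(s)}$ on $HF^-$, and $N(s)=0$ exactly when $|s+\epsilon|<(\ell+\ell')/2$. This holds for $\ell+\ell'$ consecutive values of $s$.

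Now use a triple diagram with the three basepoints of $\Theta$. A triangle determines three ${\rm Spin^c}$ structures $\mathfrak s_0,\mathfrak s_1,\mathfrak s_2$. Their differences are dual to the annuli traced by the knots in $\Theta$ \cite[Section 3]{Zem}, so they are the three winding numbers. The corresponding component of the map on $C(\Theta)$ goes between free modules of rank one and is homogeneous for all three Maslov gradings. It is therefore a monomial or zero. Setting two of the variables to $1$ shows that it is $\prod u_i^{N(\mathfrak s_i)}$.

Thus the components that survive in sutured Floer homology are indexed by $\ell+\ell'-h$ consecutive integers, where $h$ is the largest absolute winding number. This count lies between $\ell'$ and $\ell$. So these components have distinct sources, and every generator for $V(c)$ is a target. The map is onto.
\end{proof}

\section{A triviality criterion for arcs}\label{arcs}

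Let $V$, $\kappa$ and $G$ be as in Theorem \ref{arc}. Write $E$ for the exterior of $\kappa$, which is irreducible, and $k=\sum m_i$. A grid determines two pairs of curves, $\Gamma^v=\{x=\pm\frac14\}$ and $\Gamma^h=\{y=\pm\frac14\}$. Either pair $\Gamma=s_1\cup s_2$, together with a meridian $s_0$ of $\kappa$, makes $E$ a balanced sutured manifold. If $\Gamma$ has non-zero order, this is the exterior of a theta graph in the filling $Y$ of $V$ along $\Gamma$. The graph consists of $\kappa$ and the core of the filling torus. We call $\Gamma$ Floer simple if this graph is.

The next argument is modelled on Rasmussen's proof that knots of small genus are Floer simple \cite{Ras}.

\begin{lemma}\label{narrow}
For the grid in Theorem \ref{arc}, each of $\Gamma^v,\Gamma^h$ that has non-zero order is Floer simple.
\end{lemma}

\begin{proof}
Intersection with $G$ gives a relative $\Z$-grading on $C(\Theta)$ with $\deg u_0=k$, $\deg u_1=-a_1$ and $\deg u_2=-a_2$. Here $a_1+a_2=k$, and each $a_j$ is one of the sums $m_i+m_{i+1}$. Put $a=\min\{a_1,a_2\}$. By Theorem \ref{width}, the degrees of two basis elements differ by at most $k-\chi(G)<k+a$.

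Suppose that $\Gamma$ is not Floer simple. The core of the filling torus is Floer simple, so the differential is non-zero at $(u_0,u_1,u_2)=(1,0,0)$. Hence some $\partial x$ contains a term $u_0^jy$ with $j\geq1$. As $\deg x=\deg y+jk$, we get $j=1$ and $a>0$. Moreover no basis element has degree at least $\deg x+a$, or at most $\deg y-a$. So every term of $\partial x$ is divisible by $u_0$, and so is the coefficient of $y$ in every boundary.

Now set $u_1=u_2=1$ and $u_0=U$. Then $\partial x=U\xi$, where $\xi$ is a cycle in which $y$ has coefficient $1$. It is not a boundary, so it is a non-zero torsion element of $HF^-(Y)$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{arc}]
Each diagonal of a grid forms a loop with $\kappa$, and so has a winding number in $V$. Call the grid \emph{good} if these four numbers are neither all positive nor all negative, and each of $\Gamma^v,\Gamma^h$ of non-zero order is Floer simple. The given grid is good, by Lemma \ref{narrow} and because $\partial G$ is null-homologous in $V$.

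Choose a good grid with the least sum of orders. The two orders are coprime. If one of them is $1$, then $E$ is a product by Theorem \ref{product}. In that case $\kappa$ is a vertical arc in $V=(\text{annulus})\times I$, so it is trivial.

Otherwise we may assume that the vertical class $r$ and the horizontal class $c$ have winding numbers $\ell>\ell'>1$. The two lower diagonals $d,d'$ have winding numbers $\omega,\omega+\ell'$, and the upper ones have $\omega+\ell,\omega+\ell+\ell'$, where $-\ell-\ell'\leq\omega\leq0$. Rotating the grid by $\pi$ and reversing the core of $V$ replaces $\omega$ by $-\omega-\ell-\ell'$. So we may assume that $-\ell\leq\omega\leq0$.

Push $\kappa\cup d\cup d'$ into the interior of $V$ to get a theta graph $\Theta$. Its knots have winding numbers $\omega$, $\omega+\ell'$ and $\ell'$. Let $\tau$ be the Dehn twist along $\{y=\frac14\}$ that takes $r$ to $r-c$. The curve $d\cup d'$ has slope $c$, so it is a longitude of the filling torus in $V(r)$ and in $V(r-c)$. The exteriors of $\Theta$ in these two spaces are therefore $E$ with the sutures given by $\Gamma^v$ and by $\tau(\Gamma^v)$. In $V(c)$ the curve $d\cup d'$ bounds a product disk. Decomposing along it leaves the exterior of the knot $\kappa\cup d$. This is one of the knots in the theta graph of $\Gamma^h$, so it is Floer simple.

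By Lemma \ref{descent}, $\tau(\Gamma^v)$ is Floer simple. The twist $\tau$ preserves $\Gamma^h$, and the winding numbers of the twisted diagonals range from $\omega\leq0$ to $\omega+\ell\geq0$. So the twisted grid is good. Its orders are $\ell-\ell'$ and $\ell'$, contrary to our choice.
\end{proof}

\section{Graphs of intersection}\label{graphs}

Let $\gamma$ be as in Theorem \ref{criterion}, and let $X$ be its exterior in $L$. Since $0<n<p$, the knot $\gamma$ is not null-homologous. So either $\gamma$ is a core and $X$ is a solid torus, or $X$ is Seifert fibered over a disk with two exceptional fibers. In both cases $X$ is irreducible.

In the first case let $Q$ be a meridian disk of $X$, and put $T=Q$. In the second let $Q$ be an essential annulus bounded by regular fibers. It extends across a neighborhood of $\gamma$ to a Heegaard torus $T$ containing $\gamma$. We take $\partial Q$ to meet the meridians $F\cap\partial X$ minimally. We choose $Q$ to minimize first $t=|Q\cap K'|$ and then the number of circles in $Q\cap F$.

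No circle of $Q\cap F$ bounds a disk in $F-\gamma$, since exchanging an innermost such disk for a disk in $Q$ would simplify $Q$. No circle bounds a disk in $Q-K'$ either. An innermost one would bound a disk in the incompressible surface $F$, and that disk misses $\gamma$ because all points of $\gamma\cap F$ have the same sign.

The points of $T\cap K'$ are \emph{vertices}, labelled by $\Z/t$ in order along $K'$. They cut $K'$ into \emph{strands} $[i,i+1]$. The arcs of $F\cap T$ are \emph{edges}, and $p$ of them end at each vertex. As $F$ and $T$ are oriented, an edge between vertices joins vertices of opposite signs. An edge ending at the vertex $x$ is an \emph{$x$-edge}. The pieces of $F$ cut along $T$ are \emph{faces}. The boundary of a face runs along edges, its \emph{sides}, and along strands, its \emph{corners}. We orient $F$ so that each corner runs from $i$ to $i+1$.

A subset of $F$ is \emph{clean} if it misses $\gamma$. A \emph{source} is a disk face that has corners, all on the same strand. A clean source has at least two corners, since otherwise it would guide an isotopy reducing $t$. We call it a \emph{Scharlemann cycle}. Its edges do not lie in a disk of $Q$, since that disk, the strand and the face would have a punctured lens space as a neighborhood in $X$.

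Suppose that every $x$-edge joins two vertices. Cutting $F$ along the $p$ $x$-edges gives a surface of Euler characteristic $e$. It has at least $e$ disk components, which we call \emph{$x$-disks}. Let $\Delta$ be one whose interior is clean. Then the faces in $\Delta$ are disks, and their dual graph is a tree.

Write the strands as $[i,i+1]$ with $x-t\leq i<x$. A side leading from a corner $[i,i+1]$ to a corner $[j,j+1]$ is \emph{ascending} if $j>i$. An $x$-edge is never ascending. For any other edge $j\neq i+1$, and the opposite side leads from $[j-1,j]$ to $[i+1,i+2]$. So exactly one of its two sides is ascending. A face with no ascending side is a source. A walk that leaves each face through an ascending side never backtracks, so it must stop. This proves a lemma of Hayashi and Motegi.

\begin{lemma}[\cite{HM}]\label{source}
An $x$-disk with clean interior contains a source.
\end{lemma}

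\section{Organization and main tools for the proof of Theorem \ref{criterion}}\label{org}

We must show that $K'$ is $1$-bridge. The cases depend on whether $\gamma$ is a core and on the value of $t$, which is even when $\gamma$ is not a core. Table \ref{cases} lists them.

\begin{table}[ht]
\centering
\begin{tabular}{l|l|l}
Case & Main tool & Treated in\\ \hline
(A) $\gamma$ is a core & Surgery in solid tori & Proposition \ref{A}\\
(B) not a core, $t=0$ & Case (A) & Proposition \ref{B}\\
(C) not a core, $t\geq4$ & Two-cornered faces & Proposition \ref{C}\\
(D) not a core, $t=2$ & Theorem \ref{arc} & Proposition \ref{D}
\end{tabular}
\medskip
\caption{The cases of Theorem \ref{criterion}.}\label{cases}
\end{table}

\section{Cores of the lens space}\label{cores}

\begin{proposition}\label{A}
If $\gamma$ is a core, then $K'$ is $1$-bridge.
\end{proposition}

\begin{proof}
The $np$ points of $\partial Q\cap F$ have the same sign. So the edges leaving them end at vertices of one sign, say positive. If there were a negative vertex $x$, there would be at least $e>n$ $x$-disks. One of them would be clean, and Lemma \ref{source} would give a Scharlemann cycle, which is impossible in the disk $Q$. Hence all vertices are positive, all edges run to $\partial Q$, and $t=n$.

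Let $N$ be the exterior of $K\cup\gamma$ in $S^3$, with Thurston norm $\|\cdot\|$. Let $S\in H_2(N,\partial N)$ be the class of a Seifert surface for $\gamma$. Comparing boundaries gives $pS=\pm[Q\cap N]\pm n[F\cap N]$. Since $2g-1+n\leq p-1$,
\[p\|S\|\leq(n-1)+n(2g-1+n)<np.\]
So $\|S\|\leq n-1$. A norm minimizing representative with coherent boundary has a component that is a Seifert surface for $\gamma$ punctured at least $n$ times by $K$. Its genus must be zero, so $\gamma$ is unknotted in $S^3$.

Thus a non-trivial surgery on $K'\subset X$ gives a solid torus. By Gabai's theorem \cite{Gab}, $K'$ is a $0$- or $1$-bridge braid in $X$, and hence it is $1$-bridge in $L$.
\end{proof}

\section{Torus knots in the lens space}\label{torus}

Now $\gamma$ is not a core. Let $V_0,V_1$ be the solid tori bounded by $T$.

\subsection{Case (B) $t=0$}

\begin{proposition}\label{B}
If $t=0$, then $K'$ is $1$-bridge.
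\end{proposition}

\begin{proof}
Say $K'\subset V_0$. A circle of $F\cap T$ that is inessential in $T$ would miss $\gamma$ and bound a disk in $Q$. So all circles are essential. They are parallel and cross $\gamma$ in the same direction. Together they bound $F\cap V_1$, so they are meridians of $V_1$. Replace $F\cap V_1$ by meridian disks. No closed component arises, since it would have non-zero intersection number with the core of $V_1$. We obtain a minimal genus Seifert surface that meets this core in at most $n$ points of the same sign, and Proposition \ref{A} applies.
\end{proof}

\subsection{Case (C) $t\geq4$}
We show that this case does not occur. The method adapts to annuli the arguments for reducing spheres of Gordon and Luecke \cite{GL}, Hoffman \cite{Hof}, and Lee, Oh and Teragaito \cite{LOT}.

Let $Y$ be the filling of $X$ along the fiber slope, which is a connected sum of two lens spaces. Adding two meridian disks of the filling torus, the \emph{caps}, turns $Q$ into a sphere $\widehat Q$ that bounds no ball. Conversely, an annulus bounded by fibers is essential if its capped sphere bounds no ball.

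\begin{lemma}\label{swap}
Let a circle in $Q$ cut $\widehat Q$ into disks $B$ and $B'$, where $B'$ contains a cap. Let $B^*\subset Y$ be a disk with the same boundary and with interior disjoint from $\widehat Q$, made of a surface in $X$ and as many caps as $B$ has. If $|B^*\cap K'|<|B\cap K'|$, then $B$ contains a cap and $|B\cap K'|+|B^*\cap K'|\geq t$.
\end{lemma}

\begin{proof}
By minimality of $t$, the sphere $B'\cup B^*$ bounds a ball. If $B\cup B^*$ also bounded one, then $\widehat Q$ would lie in one of these balls or bound their union. So $B\cup B^*$ bounds no ball. It cannot lie in $X$, so it is a capped essential annulus, and it meets $K'$ at least $t$ times.
\end{proof}

The edges of a Scharlemann cycle $f$ cut $\widehat Q$ into open \emph{bigons}. The two caps lie in different bigons, because the edges do not lie in a disk of $Q$.

\begin{lemma}\label{half}
A bigon of $f$ that contains a cap contains at most $t/2-1$ vertices.
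\end{lemma}

\begin{proof}
Suppose it contains $v$ vertices. Let $B$ be a small neighborhood of its complement. Tube $B$ along the strand of $f$, compress along $f$, and push the result off $\widehat Q$ to get $B^*$. Lemma \ref{swap} gives $(t-v)+(t-v-2)\geq t$.
\end{proof}

\begin{lemma}\label{same}
If $t\geq4$, all Scharlemann cycles have the same strand.
\end{lemma}

\begin{proof}
If $f,f'$ have different strands, they share at most one vertex. The edges of $f'$ lie in the closure of a bigon $R$ of $f$, and the edges of $f$ lie in the closure of a bigon $R'$ of $f'$. Both bigons contain a cap, as neither set of edges lies in a disk of $Q$. Every unshared vertex lies in $R\cup R'$. So Lemma \ref{half} gives $t-1\leq t-2$.
\end{proof}

Relabel so that the strand in Lemma \ref{same} is $[1,2]\subset V_1$. A disk face is \emph{two-cornered} if its corners lie on $[0,1]$ and $[2,3]$, and both occur. Such a face lies in $V_0$. It has an edge joining $1$ and $2$, called a \emph{$12$-edge}, and it has a $03$-edge.

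Let $\Delta$ be an $x$-disk with clean interior, where $3\leq x\leq t$. Suppose that a face of $\Delta$ has ascending sides, all of them $12$-edges. Between consecutive ascending sides its corners descend from $[2,3]$ to $[0,1]$. So it is two-cornered, and all of its $12$-edges are ascending.

\begin{lemma}\label{clean}
If $t\geq4$, there is a clean $x$-disk for some $x\neq1,2$.
\end{lemma}

\begin{proof}
A point of $\gamma\cap F$ appears twice in the cut surface if it lies on an $x$-edge, and once otherwise. There are at least $e\geq2n$ $x$-disks. So if the lemma fails, every point of $\gamma\cap F$ lies on an $x$-edge for each $x\neq1,2$. This forces $t=4$, and all these points lie on $03$-edges. Moreover there are exactly $2n$ $3$-disks, and each meets $\gamma$ once, on its boundary.

Take a $3$-disk $\Delta$ in which the face meeting $\gamma$ lies in $V_0$. That face is not a source, because it has a $03$-edge. So the sources in $\Delta$ are Scharlemann cycles, and there is at least one, say $f$. Leave $f$ through one of its edges, and keep leaving through ascending sides that are not $12$-edges. The walk enters no source, so it stops at a two-cornered face. Two edges of $f$ give two different such faces, and one of them is clean.

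Hence there is a clean $03$-edge. There is also a $03$-edge crossing $\gamma$ exactly once. Together they form a closed curve in $T$ that crosses $\gamma$ once and misses the edges of $f$. But those edges contain a curve parallel to $\gamma$, a contradiction.
\end{proof}

\begin{proposition}\label{C}
We have $t\leq2$.
\end{proposition}

\begin{proof}
Suppose $t\geq4$, and let $\Delta$ be given by Lemma \ref{clean}. All faces and edges below lie in $\Delta$.

\medskip\noindent
\textit{Step 1: Let $J$ be a set of $12$-edges that omits an edge of every Scharlemann cycle. Then some two-cornered face has no edge in $J$.}

Walk in the dual tree. Leave a Scharlemann cycle through an edge outside $J$. Leave any other face through an ascending side that is in $J$ or is not a $12$-edge. The walk never backtracks, so it stops, and it stops at a face of the required kind.

\medskip\noindent
\textit{Step 2: Choosing two faces.}

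By Step 1 with $J=\emptyset$, there is a $03$-edge. So the vertices $0$ and $3$ lie in the same component $R$ of the complement of the $12$-edges in $\widehat Q$. Order the $12$-edges linearly around the vertex $1$, starting from $R$. For a Scharlemann cycle $f$, let $\alpha(f)<\beta(f)$ be its first and last edges. They bound the bigon $R_f$ of $f$ that contains $R$.

Let $f_1,\dots,f_s$ be the Scharlemann cycles whose intervals $[\alpha(f),\beta(f)]$ are minimal under inclusion, ordered so that both $\alpha$ and $\beta$ increase. For $0\leq i\leq s$, let $J_i$ be the open interval $(\alpha(f_i),\beta(f_{i+1}))$, with $\alpha(f_0)=-\infty$ and $\beta(f_{s+1})=\infty$. Step 1 applies to $J_i$ and gives a two-cornered face $g_i$. Let $\nu_i$ be the number of its $12$-edges that precede $J_i$.

Since $\nu_0=0<\nu_s$, we have $\nu_{i-1}\neq\nu_i$ for some $i$. Put $f=f_i$, $h=g_{i-1}$ and $h'=g_i$. All edges of $h$ and $h'$ lie in the closure of $R_f$. The two faces have different numbers of $12$-edges at or before $\alpha(f)$.

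\medskip\noindent
\textit{Step 3: Reducing $t$.}

Tube $\widehat Q$ along the strands $[0,1]$ and $[2,3]$. On the resulting genus two surface, $\partial h$ and $\partial h'$ are disjoint. Each crosses the meridian of each tube, always in the same direction, so each is non-separating. Compress along $h$ and $h'$. We claim that both caps then lie on one sphere component.

This is clear if $\partial h\cup\partial h'$ does not separate. Otherwise the two curves cobound an annulus $A$. Suppose that $A$ contains no cap. The ends of the tubes cut $A$ into rectangles, which match the $12$-edges of $h$ with those of $h'$. A matching rectangle contains neither a cap nor the vertices $0,3$. The complement of $R_f$ contains a cap, so two matched edges are both at or before $\alpha(f)$, or both at or after $\beta(f)$. This contradicts Step 2. If $A$ contained just one cap, a fiber in $\partial X$ would bound a disk in $X$. So $A$ contains both, and the claim follows.

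Let $B$ be a small disk neighborhood of the closure of $R_f$. The sphere just found contains $\widehat Q-B$. Let $B^*$ be the rest of it, pushed off $\widehat Q$. If $R_f$ contains $v$ vertices, then $B$ meets $K'$ in $v+2$ points and $B^*$ in at most $v-2$. By Lemma \ref{swap}, $R_f$ contains a cap and $2v\geq t$. This contradicts Lemma \ref{half}.
\end{proof}

\subsection{Case (D) $t=2$}
Call the two vertices $z$ and $w$, and put $\chi_i=\chi(F\cap V_i)$. There are $p$ edges, so $\chi_0+\chi_1=e\geq2n$.

\begin{lemma}\label{circles}
If $t=2$, then $F\cap T$ contains no circles.
\end{lemma}

\begin{proof}
First, no circle meets $\gamma$. If some disk face is clean, it is a Scharlemann cycle. Its edges contain a curve parallel to $\gamma$, which any circle meeting $\gamma$ would cross. If no disk face is clean, then the faces on both sides of every point of $\gamma\cap F$ are disks, since there are at least $2n$ disk faces. A circle through such a point would then lie on a sphere component of $F$.

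An inessential circle would bound a disk missing $\gamma$ and containing a vertex, hence containing all edges. This would give $n=0$. An essential circle is parallel to $\gamma$. Since $p>n$, some edge is clean, so one of the two annuli between the circle and $\gamma$ misses $K'$. Then $\gamma$ is isotopic in $M$ into $F$, which again gives $n=0$.
\end{proof}

\begin{proposition}\label{D}
If $t=2$, both strands of $K'$ are trivial.
\end{proposition}

\begin{proof}
By Lemma \ref{circles} and Section \ref{grids}, each $F\cap V_i$ is a surface of the kind in Theorem \ref{arc}. So the strand in $V_i$ is trivial if $\chi_i>0$. We may thus assume $\chi_0\leq0$, and it remains to treat the strand in $V_0$. At most $n$ faces in $V_1$ meet $\gamma$. So the number $q$ of Scharlemann cycles in $V_1$ satisfies
\begin{equation}\label{count}
q\geq\chi_1-n\geq n-\chi_0>0.
\end{equation}
The clean edges lie in the annulus $Q$. They fall into two parallel classes, and each Scharlemann cycle uses both. Each remaining edge crosses $\gamma$ exactly once, so there are $n$ of these.

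If the two clean classes are opposite diagonals, then every $m_i+m_{i+1}$ is at least $q>-\chi_0$, and Theorem \ref{arc} applies. Otherwise they are $d_1$ and $d_2$, with $m_1,m_2\geq q$ and $m_3+m_4=n$.

A band across a square of the grid replaces a copy of $d_2$ and a copy of $d_4$ by copies of $d_1$ and $d_3$. Attach $m_4$ such bands to $F\cap V_0$. The new surface has Euler characteristic $\chi_0-m_4$ and multiplicities $(m_1+m_4,\,m_2-m_4,\,n,\,0)$. Complete $d_1,d_2,d_3$ to a grid in which $d_1$ and $d_2$ are opposite. Theorem \ref{arc} then applies if $m_2>2m_4-\chi_0$. By symmetry it also applies if $m_1>2m_3-\chi_0$.

By \eqref{count}, both inequalities fail only if $m_3=m_4=n/2$ and $m_1=m_2=q=n-\chi_0$. In that case the Scharlemann cycles in $V_1$ use all clean edges. Equality in \eqref{count} also shows that the other $n$ edges lie on $n$ distinct disk faces in $V_1$, each of which therefore has a single side. So $d_3$ and $d_4$ are both homotopic to the strand in $V_1$. Then $d_3\cup d_4$, which is parallel to $\gamma$, is null-homotopic in $V_1$. This is a contradiction.
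\end{proof}

Propositions \ref{A}, \ref{B}, \ref{C} and \ref{D} prove Theorem \ref{criterion}.

\section{Monodromies of small dilatation}\label{small}

It remains to show that, when the dilatation is small, a shortest orbit lies on a Heegaard torus. We use three results.

\begin{theorem}[Farb, Leininger and Margalit \cite{FLM}; see also Agol \cite{Ago}]\label{flm}
Consider the pseudo-Anosov maps of surfaces $\Sigma$ whose dilatation satisfies $\lambda^{|\chi(\Sigma)|}\leq P$. After the singular orbits are removed, their mapping tori fall into finitely many homeomorphism types.
\end{theorem}

\begin{theorem}[Fried \cite{Fri}]\label{fried}
The fibers in the open cone over a fibered face of a hyperbolic $3$-manifold are cross-sections of one flow, and their first return maps are the pseudo-Anosov monodromies. The normalized dilatation extends to a continuous function on the open face that tends to infinity at its boundary.
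\end{theorem}

The \emph{rational genus} of a knot is the infimum of $\chi_-(S)/2d$, over oriented surfaces $S$ in its exterior whose boundary runs algebraically $d>0$ times along it. Here $\chi_-$ is minus the Euler characteristic after disks and spheres are discarded.

\begin{theorem}[Calegari and Gordon \cite{CG}]\label{cg}
A knot of rational genus less than $1/402$ in a lens space lies on a Heegaard torus, or is a non-separating orientation-preserving curve on a Klein bottle.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that there are infinitely many exceptions $(K_i,p_i)$, with fibers $F_i$, monodromies $\phi_i$ and lens spaces $L_i$. We pass to subsequences freely.

\medskip\noindent
\textit{Step 1: A common parent.}

By Theorem \ref{flm}, the exteriors of the singular orbits in the knot exteriors are all the same manifold $N$. We may assume that the torus $T_0\subset\partial N$ always belongs to $K_i$, and that the punctured fibers $F_i^\circ$ lie in one fibered cone, with flow $\Phi$. Each other boundary torus $T_l$, for $1\leq l\leq j$, surrounds a singular orbit $\gamma_l$. Its meridian $r_l$ and period $a_l$ depend on $i$, and the boundary of $F_i^\circ$ on $T_l$ is $\partial_lF_i^\circ=a_lr_l$.

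The class of $F_i^\circ$ determines the exterior of $K_i$, and a hyperbolic manifold has at most three cyclic fillings \cite{CGLS}. So we may assume these classes are distinct. Since there are at most $4g_i-2$ singular points, $|\chi(F_i^\circ)|\leq3|\chi(F_i)|$. Hence $g_i\to\infty$, and the $F_i^\circ$ have normalized dilatation at most $P^3$. As $2g_i\leq p_i\leq4g_i$, Theorem \ref{fried} lets us assume that $[F_i^\circ]/p_i$ converges to a class $\psi$ in the open cone.

Fix an integral class $\psi_0$ in the open cone. For some $0<\varepsilon<1$, the class $[F_i^\circ]-\varepsilon p_i\psi_0$ lies in the cone for all large $i$. Therefore
\begin{equation}\label{long}
\text{every closed orbit of $\Phi$, including those on $\partial N$, meets $F_i^\circ$ at least $\varepsilon p_i$ times.}
\end{equation}

Let $\delta$ be a closed orbit on $T_0$. The vectors $\delta$ and $\partial_0\psi$ are independent, because $\psi$ pairs positively with $\delta$. By \eqref{deg}, the surgery slope has intersection number at most $1$ with $\delta$, and it has intersection number $1$ with $\partial_0F_i^\circ/p_i$. So it takes finitely many values, and we may assume it is constant. Filling $T_0$ along it gives a fixed manifold $Z$, which is the exterior of $\gamma_1\cup\dots\cup\gamma_j$ in every $L_i$.

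\medskip\noindent
\textit{Step 2: The periods satisfy no short relation.}

Let $d<\varepsilon p_i$. By \eqref{long}, every fixed point of $\phi_i^d$ is an interior singularity whose prongs are rotated, so it has index $1$. By \eqref{zeta}, the series $\zeta$ agrees with $\prod_l(1-t^{a_l})^{-1}$ in degrees below $\varepsilon p_i$. Its coefficients are at most $1$. So for integers $c_l$,
\begin{equation}\label{free}
\sum c_la_l=0\ \text{ and }\ \sum|c_l|a_l<\varepsilon p_i\quad\Longrightarrow\quad c_1=\dots=c_j=0.
\end{equation}

\medskip\noindent
\textit{Step 3: A limiting matrix is invertible.}

The kernel $\Lambda$ of $H_1(\partial Z)\to H_1(Z)$ is a lattice of rank $j$. Write $v_l$ for the component of $v$ on $T_l$, and define linear maps $\Lambda\otimes\R\to\R^j$ by
\[A_i(v)=\Bigl(\frac{a_l}{p_i}\,r_l\cdot v_l\Bigr)_l,\qquad A(v)=(\partial_l\psi\cdot v_l)_l.\]
Then $A_i\to A$. We claim that $A$ is invertible.

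If not, Dirichlet's approximation theorem gives a non-zero $v\in\Lambda$ with $|A(v)|_1<\varepsilon$. For large $i$, the integers $c_l=r_l\cdot v_l$ satisfy $\sum|c_l|a_l<\varepsilon p_i$. Up to a common sign, $v_l$ is homologous to $c_l\gamma_l$ in $L_i$. Since $v$ is null-homologous and $[\gamma_l]=a_l\in\Z/p_i$, the sum $\sum c_la_l$ is divisible by $p_i$. So it is zero, and \eqref{free} shows that every $c_l$ vanishes. Then $v$ is a non-zero combination of meridians that bounds in $Z$. This is impossible, because $H_2(L_i)=0$.

\medskip\noindent
\textit{Step 4: The shortest orbit.}

By Lemma \ref{short}, a shortest closed orbit has period $n\leq\sqrt{p_i}$, and $2n\leq p_i-2g_i+1$. For large $i$ it is singular, by \eqref{long}; say it is $\gamma_1$. Put
\[v=A_i^{-1}(n/p_i,0,\dots,0).\]
This is a rational vector with $r_1\cdot v_1=1$ and $r_l\cdot v_l=0$ for $l>1$. By Step 3, it is the boundary of a rational class in $H_2(Z,\partial Z)$ of Thurston norm at most $Cn/p_i$, where $C$ does not depend on $i$.

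Represent a multiple of this class by a norm minimizing surface with coherent boundary. Its boundary on $T_l$ consists of meridians for $l>1$, and we cap these off in $L_i$. The result shows that $\gamma_1$ has rational genus at most $C/\sqrt{p_i}$ in $L_i$. So Theorem \ref{cg} applies for large $i$.

A non-separating orientation-preserving curve on a Klein bottle has order at most two in homology, whereas $0<2n<p_i$. Hence $\gamma_1$ lies on a Heegaard torus of $L_i$. By Theorem \ref{criterion}, $(K_i,p_i)$ is a Berge surgery. This contradiction completes the proof.
\end{proof}

\end{document}
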